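# A distribution-free Kolmogorov constant for halfspaces and linear classifiers in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest deviation of an empirical distribution from its population over the halfspaces of $\mathbb R^d$ controls both the error of sample halfspace depth and the overfitting of linear classifiers. Its order $\sqrt{d/n}$ is classical, but for $d\ge2$ its law depends on the population. We show that, within the log-concave family, this dependence disappears to first order in high dimension. For every log-concave population, as $d\to\infty$ and $n/d\to\infty$, the deviation equals $(\kappa+o(1))\sqrt{d/n}$ with an explicit $\kappa=1.0906\ldots$. The same holds for the gap between risk and empirical risk of linear rules, whatever the labels. For mixtures of up to $d^a$ log-concave laws, $a<1$, with different covariances and arbitrary radial scalings, $\kappa$ is the sharp upper constant. The proof rests on a decomposition of all projections of a log-concave vector, including the non-Gaussian ones. As an application we obtain the minimal penalty for choosing the dimension in functional classification.

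## 1 Introduction

Functional data are usually classified after being mapped to a finite-dimensional space, whose dimension has to be chosen. Mosler and Mozharovskyi (2014) map each curve to $L$ local averages and $S$ average slopes. They screen the pairs $(L,S)$ by adding a Vapnik–Chervonenkis penalty, built on the count of Cover (1965), to the empirical risk of a linear rule. With $d=L+S$ and $n$ curves, this penalty has order $\sqrt{(d/n)\log(n/d)}$. It stands in for the amount by which a linear rule can overfit, and we ask what that amount really is.

The question goes back to Vapnik and Chervonenkis (1971). Chaining gives the distribution-free order $\sqrt{d/n}$ (Talagrand, 1994; Haussler, 1995); see Kontorovich and Larsen (2026) for recent refinements. Sharper information exists for Gaussian data. Diaconis and Freedman (1984), Bickel et al. (2018) and Montanari and Zhou (2022) study how far an empirical projection can be from normal. Gardner and Derrida (1988) and Abbara et al. (2020) treat random labels by the replica method. Variational formulas for the Gaussian perceptron at fixed $n/d$ have recently been proved (OpenAI, 2026; Chen and Mourrat, 2026).

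Two difficulties remain. First, the distribution-free bounds do not identify the constant, so they cannot calibrate a penalty. Second, the exact Gaussian results do not transfer to general log-concave data. Universality theorems such as that of Montanari and Saeed (2022) need every admissible projection to be nearly normal. The central limit theorem of Klartag (2007) provides this only for most projections. A supremum over exponentially many halfspaces may well be attained in an exceptional direction.

### 1.1 Two benchmark problems

First, label $n$ observations by fair coin tosses. Every rule has risk $1/2$. How far below $1/2$ is the smallest empirical risk of a linear rule?

Second, draw $n$ observations from a centrally symmetric distribution. Its centre has halfspace depth $1/2$. How far below $1/2$ is the sample depth of the centre? This is the multivariate form of the sign test of Hodges (1955).

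### 1.2 The new result

For every log-concave distribution, both questions have the answer $(\kappa+o(1))\sqrt{d/n}$, where

$$\kappa=\frac1{\sqrt{2\pi}}+\frac{\pi+2\log(1+\sqrt2)}{4\sqrt\pi}=1.0906\ldots \tag{1}$$

More generally, this is the Kolmogorov distance over halfspaces, and it is the uniform gap between risk and empirical risk for arbitrary labels. So the ball, the cube, the simplex and the Gaussian law all overfit by the same amount. No mixture of up to $d^a$ log-concave laws with comparable covariances overfits more.

For Gaussian data, (1) comes from evaluating the known formula of Crisanti and Sommers (1992), in a form familiar from Subag (2021). Our contribution is that the constant does not depend on the distribution. We split the sphere into few cells. Within a cell, all projections consist of one common non-Gaussian shift plus independent Gaussian variables, and a common shift can only reduce overfitting. For mixtures, the components are then merged by a convexity argument and the interpolation bound of Guerra (2003).

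### 1.3 Overview

Section 2 fixes the model and passes to a Gaussian process. Section 3 decomposes log-concave projections. Section 4 derives the constant, and Section 5 proves the main theorem. Section 6 applies it to depth and to the choice of $L$ and $S$. Section 7 concludes. A standard approximation argument is given in the Appendix.

## 2 Linear rules and the halfspace process

Consider $n$ independent copies of $(X,Y)\in\mathbb R^d\times\{0,1\}$, and let $P$ be the law of $X$. An open or closed halfspace $H$ defines a linear rule with loss $f_H(x,y)=1\{y\ne 1_H(x)\}$, risk $\mathcal E(H)=Ef_H$ and empirical risk $\hat{\mathcal E}_n(H)$. We study

$$\Delta_n=\sup_H|\mathcal E(H)-\hat{\mathcal E}_n(H)|=\sup_H\big(\mathcal E(H)-\hat{\mathcal E}_n(H)\big).$$

The two suprema agree because complements of halfspaces are halfspaces. For $Y\equiv0$ we get the Kolmogorov distance $\Delta_n=\sup_H|P_n(H)-P(H)|$.

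A random vector is *isotropic* if it has mean zero and identity covariance. Our model is the following.

**(M)** $P$ is a mixture, with weights $\pi_1,\dots,\pi_K$, of the laws of $\mu_k+R_kA_kX_k$. Here $X_k$ is isotropic and log-concave, and $R_k>0$ is a random scale independent of $X_k$. The matrices $A_k$ are symmetric positive definite, with $|A_kv|\le e^d|A_lv|$ for all $k,l,v$.

The case $K=1$ contains all log-concave densities and all multivariate $t$-distributions. Nothing is assumed about the conditional law of $Y$.

Throughout, $d\ge3$, $Z$ is a standard Gaussian vector, and $C,c$ are absolute constants unless indexed. Two facts on an isotropic log-concave vector $X$ are used.

- **(L1)** For $|w|=1$, the density of $w\cdot X$ is at most $\min(1,Ce^{-c|t|})$ (Lovász and Vempala, 2007).
- **(L2)** $\operatorname{Var}f(X)\le\psi\,E|\nabla f(X)|^2$ for smooth $f$, with $\psi\le C\log d$ (Klartag, 2023).

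We also use the Sudakov–Fernique inequality in the form of Vitale (2000). If centred Gaussian vectors satisfy $E(G_s-G_t)^2\le E(G'_s-G'_t)^2$ for all $s,t$, then $E\max_t(G_t+h_t)\le E\max_t(G'_t+h_t)$ for all constants $h_t$. Adding independent $N(0,\gamma/2)$ variables to $G'$ gives, on a finite set $T$,

$$E(G_s-G_t)^2\le E(G'_s-G'_t)^2+\gamma\ \ \forall s,t\quad\Longrightarrow\quad E\max G\le E\max G'+\sqrt{\gamma\log|T|}. \tag{2}$$

Let $(W_H)$ be the centred Gaussian process with covariance $Ef_Hf_{H'}$. Its variances are at most 1, and

$$E(W_H-W_{H'})^2=P(H\triangle H').$$

These increments do not involve the labels.

**Proposition 1 (Gaussian reduction).** *Let $d\to\infty$ and $n/d\to\infty$. The following hold uniformly in the law of $(X,Y)$.*

*(i) For deterministic sets $T$ of halfspaces with $\log|T|=O(d)$,*
$$\sqrt n\,E\max_T(\mathcal E-\hat{\mathcal E}_n)=E\max_TW+o(\sqrt d).$$

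*(ii) For each $\eta\in(0,1/2)$ there is a set $T_\eta$ with $\log|T_\eta|\le Cd\log(1/\eta)$ and*
$$\sqrt n\,E\Delta_n\le E\max_{T_\eta}W+\big(C\sqrt{\eta\log(1/\eta)}+o(1)\big)\sqrt d .$$

The proof is in the Appendix.

## 3 A decomposition of log-concave projections

In this section $X$ is isotropic and log-concave. Put $\Lambda(s)=\log Ee^{s\cdot X}$, and let $\mathcal K_j=\nabla^j\Lambda(0)$ be the cumulant tensors. Write $\mathcal K_j(\delta)$ for the contraction of $\mathcal K_j$ with a vector $\delta$, viewed as a $d\times d^{j-2}$ matrix. Define the seminorm

$$\|\delta\|_p=\sum_{j=3}^p\|\mathcal K_j(\delta)\|_{\rm op}.$$

It bounds every joint cumulant of order $3,\dots,p$ of $\delta\cdot X$ with other projections $v\cdot X$, $|v|\le1$.

We first show that this seminorm has small Gaussian mean. Covering arguments based on such a bound follow the gradient-complexity idea of Eldan (2018). Cumulant tensors are also central in Bizeul et al. (2026).

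**Lemma 1.** $E\|Z\|_p\le C_p(\log d)^{(p+1)/2}$.

*Proof:* Define the tensor-valued Appell polynomials by
$$e^{s\cdot x-\Lambda(s)}=\sum_{j\ge0}\langle\mathcal A_j(x),s^{\otimes j}\rangle/j!.$$
For $j\ge1$ and a symmetric tensor $M$, the variable $\langle\mathcal A_j(X),M\rangle$ is centred, and $\partial_i\langle\mathcal A_j,M\rangle=j\langle\mathcal A_{j-1},M(e_i,\cdot)\rangle$. Induction with (L2) gives
$$E\langle\mathcal A_j(X),M\rangle^2\le(j!)^2\psi^j|M|^2,$$
where $|M|$ is the Euclidean norm. Hence the $d^a\times d^b$ matrix $E[\mathcal A_a\otimes\mathcal A_b]$ has operator norm at most $a!\,b!\,\psi^{(a+b)/2}$.

The generating function of these matrices is $\exp(\Lambda(s+t)-\Lambda(s)-\Lambda(t))$. So $E[\mathcal A_a\otimes\mathcal A_b]$ is a sum of tensor products of cumulant tensors. The sum runs over the partitions of the $a+b$ indices in which every block contains both a row index and a column index. The partition with one block contributes $\mathcal K_{a+b}$. Operator norms multiply under tensor products, so induction on $a+b$ gives

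$$\|\mathcal K_{a+b}\|_{a|b}\le C_{a+b}\,\psi^{(a+b)/2}\qquad(a,b\ge1), \tag{3}$$

where the left side is the operator norm as a $d^a\times d^b$ matrix.

Now write $\mathcal K_j(Z)=\sum_iZ_iM_i$ with $M_i=\mathcal K_j(e_i)$. We have
$$\Big\|\sum_i M_iM_i^\top\Big\|=\|\mathcal K_j\|^2_{1|j-1},\qquad \Big\|\sum_i M_i^\top M_i\Big\|=\|\mathcal K_j\|^2_{2|j-2}.$$
Let $\sigma^2$ be the larger of the two. By the inequality for Gaussian matrix series (Tropp, 2015, Theorem 4.1.1),
$$E\|\mathcal K_j(Z)\|_{\rm op}\le\sqrt{2\sigma^2\log(d+d^{j-2})}.$$
Now apply (3) and sum over $j$. □

**Theorem 1 (Decomposition of all projections).** *For each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every isotropic log-concave $X$ in $\mathbb R^d$ admits a map $m:S^{d-1}\to\mathbb R^d$ with the following properties.*

*(a) The map takes at most $\exp(C_\varepsilon(\log d)^{C_\varepsilon})$ values.*

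*(b) It vanishes outside a set of uniform measure at most $C_\varepsilon(\log d)^{C_\varepsilon}d^{-1/2}$.*

*(c) If $m(w)=m(w')=m$, then $(w\cdot X,\,w'\cdot X)$ can be coupled with*
$$\big(m\cdot X'+(w-m)\cdot Z,\ \ m\cdot X'+(w'-m)\cdot Z\big)$$
*so that, with probability at least $1-\varepsilon$, both coordinates differ by at most $\varepsilon$. Here $X'$ is a copy of $X$ independent of $Z$.*

*Proof:* Write $\delta=w-m$ and $\delta'=w'-m$. We first claim that there are $p$ and $\tau>0$, depending only on $\varepsilon$, such that the coupling in (c) exists whenever

$$|m|,|\delta|,|\delta'|\le1,\qquad \|\delta\|_p,\|\delta'\|_p\le\tau,\qquad|\delta\cdot m|,|\delta'\cdot m|\le\tau. \tag{4}$$

If not, take counterexamples, in any dimensions, with $p\to\infty$ and $\tau\to0$. By (L1), the vectors $(m\cdot X,\delta\cdot X,\delta'\cdot X)$ have uniformly exponential tails. A subsequence therefore converges in law, with all moments, to some $(B,V,V')$ with exponential tails.

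By (4), $B$ is uncorrelated with $V$ and $V'$, and every cumulant of order at least three involving $V$ or $V'$ vanishes. The cumulant generating function is analytic near zero. So it is the sum of that of $B$ and a quadratic form in the other two arguments. Thus $(V,V')$ is Gaussian and independent of $B$.

It follows that $(m\cdot X',\delta\cdot Z,\delta'\cdot Z)$ has the same limit. The Prokhorov distance between the two sequences tends to zero, and Strassen's theorem provides the coupling. This contradiction proves the claim.

It remains to construct $m$. If $\|w\|_p\le\tau$, put $m(w)=0$. Lemma 1 and Markov's inequality give (b).

For the other $w$, put $J=\lceil\tau^{-2}\rceil$ and $\tau_j=6^{-j}\tau$ for $0\le j\le J$. By the dual Sudakov inequality (Ledoux and Talagrand, 1991, Section 3.3), the sphere has a $\tau_j$-net $N_j$ for $\|\cdot\|_p$ with
$$\log|N_j|\le C(E\|Z\|_p/\tau_j)^2.$$
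Choose $c_j\in N_j$ with $\|w-c_j\|_p\le\tau_j$. Let $m_j$ be the point of least Euclidean norm in the closed convex set
$$Q_j=\{x:\|x-c_j\|_p\le2\tau_j\}.$$
The set $Q_j$ contains the $\|\cdot\|_p$-ball of radius $\tau_j$ about $w$ and lies in that of radius $3\tau_j$. Hence $w\in Q_{j+1}\subset Q_j$, and $|m_0|\le\dots\le|m_J|\le1$. Some $j<J$ therefore satisfies $|m_{j+1}|^2-|m_j|^2\le1/J$. Put $m(w)=m=m_{j+1}$. This point is determined by $j$ and $c_{j+1}$, so Lemma 1 gives (a).

We check (4). First, $\|\delta\|_p\le3\tau_{j+1}=\tau_j/2$. Minimality of $m$ gives $\delta\cdot m\ge0$, and hence $|\delta|\le1$. For $s\in[0,1]$, the point $m-s\delta=w-(1+s)\delta$ lies in $Q_j$. Therefore
$$|m-s\delta|^2\ge|m_j|^2\ge|m|^2-1/J,$$
so $2s\,\delta\cdot m\le1/J+s^2$. Taking $s=J^{-1/2}$ yields $\delta\cdot m\le\tau$. □

## 4 The constant $\kappa$

Two centred Gaussian halfspaces whose unit normals have inner product $q$ disagree with probability

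$$\tfrac1\pi\arccos q=2(\xi(1)-\xi(q)),\qquad\text{where }\ \xi(q)=\tfrac1{2\pi}\arcsin q.$$

The Taylor coefficients of $\xi$ are nonnegative, and $\xi''(q)=\frac q{2\pi}(1-q^2)^{-3/2}$. Put $q_*=2^{-1/2}$. Then
$$\frac{\xi'(q_*)}{q_*}=\xi''(q_*)=\frac1\pi,\qquad\text{and}\qquad \frac{\xi'(q)}q\ge\frac1\pi\ \text{ on }(0,1).$$
The substitution $v^4=(1-q^2)/q^2$ shows that (1) can be written as

$$\kappa=\frac1{\sqrt{2\pi}}\Big(1+2\int_0^1\frac{dv}{1+v^4}\Big)=\frac{q_*}{\sqrt\pi}+\int_{q_*}^1\sqrt{\xi''(q)}\,dq. \tag{5}$$

Two further properties are needed.

First, $\varphi=(\xi'')^{-1/2}$ is decreasing. It is strictly concave on $(q_*,1)$, because
$$\frac{\varphi''}{\varphi}=\frac34\Big(\frac1{q^2}-\frac{q^2}{(1-q^2)^2}\Big).$$

Second, let $\hat\xi$ equal $\xi$ on $[q_*,1]$ and equal the tangent to $\xi$ at $q_*$ on $[-1,q_*]$. Then $\hat\xi$ is convex and $\frac12$-Hölder, and

$$\hat\xi\le\xi\quad\text{on }[-1,1]. \tag{6}$$

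On $[0,1]$ this follows from convexity of $\xi$. On $[-1,0]$ the function $\xi$ is concave, so it suffices to check $q=-1$. There (6) reads $\pi/4-1-\sqrt2\le-\pi/2$, which is true.

The next bound is an instance of the method of Guerra (2003), in the form of Aizenman et al. (2003), with the cascades of Ruelle (1987). We prove it because $\hat\xi$ is not itself a covariance function of the usual type.

**Proposition 2 (Upper comparison).** *Let $(G_t)$ be a centred Gaussian vector indexed by a finite set $T$, and let $u_t\in S^{\ell-1}$. Suppose that*
$$\tfrac12E(G_t-G_{t'})^2\le\xi(1)-\hat\xi(u_t\cdot u_{t'})+\varepsilon\qquad\text{for all }t,t'.$$
*Then $E\max G\le\kappa\sqrt\ell+\sqrt{2\varepsilon\log|T|}$.*

*Proof:* Choose $q_*=q_1<\dots<q_r<1$ and put
$$\theta(q)=q\xi'(q)-\xi(q),\qquad b_j=\sqrt{\ell\,\xi''(q_j)},\qquad\sigma_j^2=\xi'(q_{j+1})-\xi'(q_j),\qquad\zeta_j=\frac{b_{j+1}-b_j}{\sigma_j^2}.$$
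By Cauchy's mean value theorem, $\zeta_j=-\sqrt\ell\,\varphi'(s_j)$ for some $s_j\in(q_j,q_{j+1})$. Hence $0<\zeta_1<\dots<\zeta_{r-1}$.

*The cascade.* Consider the tree with leaves $\alpha\in\mathbb N^{r-1}$. Summing independent Gaussian variables along paths, construct $z_\alpha\in\mathbb R^\ell$ and $y_\alpha\in\mathbb R$ with
$$Ez_\alpha z_{\alpha'}^\top=\xi'(q_j)I,\qquad Ey_\alpha y_{\alpha'}=\theta(q_j)$$
whenever $\alpha$ and $\alpha'$ share exactly $j-1$ initial coordinates. Attach to the children of each node of depth $j-1$ the points of an independent Poisson process with intensity $\zeta_je^{-\zeta_jx}dx$. Let $h_\alpha$ be the sum of these points along the path to $\alpha$.

For such a Poisson process $(x_i)$ with parameter $\zeta$ and i.i.d. marks $V_i$, the variable $\max_i(x_i+V_i)$ is distributed as $\zeta^{-1}(\log Ee^{\zeta V}+\text{a standard Gumbel variable})$. Apply this level by level. The Gumbel terms have the required exponential moments because $\zeta_j$ increases. We obtain

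$$E\max_\alpha(h_\alpha+F(z_\alpha))=c_\zeta+EF_1\big(\sqrt{\xi'(q_1)}\,Z\big),$$

where $F_r=F$ and $F_j(x)=\zeta_j^{-1}\log Ee^{\zeta_jF_{j+1}(x+\sigma_jZ)}$. The constant $c_\zeta$ depends only on the $\zeta_j$.

We use this with $F(x)=b_r/2+|x|^2/(2b_r)\ge|x|$. Since $b_{j+1}-\zeta_j\sigma_j^2=b_j$, each step replaces $|x|^2/(2b_{j+1})$ by
$$\frac{|x|^2}{2b_j}+\frac{\ell}{2\zeta_j}\log\frac{b_{j+1}}{b_j}\le\frac{|x|^2}{2b_j}+\frac{\ell\sigma_j^2}{2b_j}.$$
Therefore

$$E\max_\alpha(h_\alpha+|z_\alpha|)\le c_\zeta+\frac12\Big(b_r+\frac{\ell\xi'(q_1)}{b_1}+\sum_{j<r}\frac{\ell\sigma_j^2}{b_j}\Big). \tag{7}$$

The same recursion for $y_\alpha$, together with $\theta'(q)=q\xi''(q)$, gives

$$E\max_\alpha(h_\alpha+y_\alpha)=c_\zeta+\frac12\sum_{j<r}\zeta_j\big(\theta(q_{j+1})-\theta(q_j)\big)\ge c_\zeta+\frac12\sum_{j<r}q_j(b_{j+1}-b_j). \tag{8}$$

*The comparison.* Put $\gamma=\varepsilon+\xi(1)-\xi(q_r)-(1-q_r)\xi'(q_r)\ge0$, and let the $g_t$ be independent standard normal variables. We compare $G_t+y_\alpha$ with $z_\alpha\cdot u_t+\sqrt\gamma\,g_t$.

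Let $\alpha,\alpha'$ share $j-1$ initial coordinates, and let $q=u_t\cdot u_{t'}$. Convexity gives $\hat\xi(q)\ge\xi'(q_j)q-\theta(q_j)$. For $t\ne t'$, half the mean squared increment of the first process is therefore at most
$$\xi(1)+\varepsilon+\theta(q_r)-\xi'(q_j)q=\xi'(q_r)-\xi'(q_j)q+\gamma.$$
The right side is the corresponding quantity for the second process. For $t=t'$ the required inequality is $\theta(q_r)-\theta(q_j)\le\xi'(q_r)-\xi'(q_j)$, which also holds.

Apply Sudakov–Fernique conditionally on $(h_\alpha)$, first to finite sets of leaves and then by monotone convergence:
$$E\max G+E\max_\alpha(h_\alpha+y_\alpha)\le E\max_\alpha(h_\alpha+|z_\alpha|)+\sqrt{2\gamma\log|T|}.$$
Inserting (7) and (8) and summing by parts yields
$$E\max G\le\frac12\Big(q_1b_1+\frac{\ell\xi'(q_1)}{b_1}+(1-q_r)b_r+\sum_{j<r}\Big[(q_{j+1}-q_j)b_{j+1}+\frac{\ell\sigma_j^2}{b_j}\Big]\Big)+\sqrt{2\gamma\log|T|}.$$
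The first two terms in the bracket both equal $q_*\sqrt{\ell/\pi}$. As the mesh tends to zero, the sum tends to $2\sqrt\ell\int_{q_*}^{q_r}\sqrt{\xi''}$. As $q_r\to1$, we have $(1-q_r)b_r\to0$ and $\gamma\to\varepsilon$. The claim follows from (5). □

For the lower bound, let $\xi_p$ be the Taylor polynomial of $\xi$ of degree $p$. Let $\Gamma_p$ be the centred Gaussian field on $S^{\ell-1}$ with covariance $\xi_p(u\cdot u')$. The zero-temperature Crisanti–Sommers formula (Chen and Sen, 2017, Theorem 1; in this form in Huang and Sellke, 2023, Section 2) states that

$$\kappa_p:=\lim_{\ell\to\infty}\frac{E\max\Gamma_p}{\sqrt\ell}=\inf_\phi\frac12\Big(\xi_p'(0)\phi(0)+\int_0^1\Big(\xi_p''\phi+\frac1\phi\Big)dq\Big).$$

The infimum is over positive, nonincreasing, concave functions $\phi$ on $[0,1]$.

**Proposition 3 (Lower comparison).** $\liminf_{p\to\infty}\kappa_p\ge\kappa$.

*Proof:* Since $\xi_p'/\xi'\to1$ uniformly on $[0,q_*]$, there are $\lambda_p\to1/\pi$ with $\xi_p'(q)\ge\lambda_pq$ on this interval. Because $\phi$ is positive and nonincreasing, integration by parts gives
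$$\xi_p'(0)\phi(0)+\int_0^{q_*}\xi_p''\phi\ge\lambda_p\int_0^{q_*}\phi.$$
The arithmetic–geometric mean inequality then yields $\kappa_p\ge q_*\sqrt{\lambda_p}+\int_{q_*}^1\sqrt{\xi_p''}$. By monotone convergence, the right side tends to (5). □

## 5 The distribution-free limit

**Theorem 2.** *Fix $a<1$. Let $d\to\infty$ and $n/d\to\infty$, and let $P$ satisfy (M) with $K\le d^a$. The following hold uniformly in the law of $(X,Y)$.*

*(i) $E\Delta_n\le(\kappa+o(1))\sqrt{d/n}$.*

*(ii) If $A_1=\dots=A_K$, in particular if $P$ is any log-concave density, then*
$$E\Delta_n=(\kappa+o(1))\sqrt{d/n}.$$
*The lower bound is attained among halfspaces whose boundaries contain all the $\mu_k$.*

By McDiarmid's inequality,

$$\Pr\big(|\Delta_n-E\Delta_n|>t\sqrt{d/n}\big)\le2e^{-2t^2d}. \tag{9}$$

So both statements also hold in probability. The same inequality applies to the supremum over any subfamily of halfspaces.

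*Proof of (i):* Fix $\eta,\varepsilon\in(0,1/8)$. Let $T_\eta$ be as in Proposition 1, and let $m_k(\cdot)$ be the map of Theorem 1 for $X_k$.

*Step 1: cells.* Up to a null set, each $H\in T_\eta$ has the form $\{x:v\cdot x>v_0\}$ with $|A_1v|=1$. Put
$$r_k=|A_kv|\in[e^{-d},e^d],\qquad w_k=\frac{A_kv}{r_k},\qquad\beta_k=\frac{v_0-v\cdot\mu_k}{r_k},\qquad\rho_k=|w_k-m_k(w_k)|\le1.$$
In component $k$, the event $X\in H$ becomes $w_k\cdot X_k>\beta_k/R_k$. Let $\chi$ be the indefinite integral of the bound in (L1), and put $\Psi_k(\beta)=E\chi(\beta/R_k)$. This function is increasing and bounded by an absolute constant.

Partition $T_\eta$ into cells so that, within a cell and for every $k$:

- $m_k(w_k)$ has a constant value $m_k$;
- $\Psi_k(\beta_k)$ varies by at most $\varepsilon$;
- $\log r_k$ varies by at most $\varepsilon^3$;
- either $\rho_k<\varepsilon^2$ throughout, or $\rho_k\ge\varepsilon^2$ throughout and $\log\rho_k$ varies by at most $\varepsilon$.

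By Theorem 1(a), the logarithm of the number of cells is at most $K\,C'_\varepsilon(\log d)^{C'_\varepsilon}=o(d)$.

*Step 2: one component.* Fix a cell. Put $u_k=(w_k-m_k)/\rho_k$ if $\rho_k\ge\varepsilon^2$, and $u_k=e_1$ otherwise. Let $H'$ be a second member of the cell, with primed parameters. We claim that, in component $k$, the probability of $H\triangle H'$ is at most

$$\tfrac1\pi\arccos(u_k\cdot u_k')+C\varepsilon. \tag{10}$$

Replacing $\beta_k'$ by $\beta_k$ changes this probability by at most $|\Psi_k(\beta_k)-\Psi_k(\beta'_k)|\le\varepsilon$. After conditioning on $R_k$, both halfspaces then have a common threshold $t$.

Suppose $\rho_k<\varepsilon^2$. Then $|w_k-w_k'|\le2\varepsilon^2$. Disagreement requires $|(w_k-w_k')\cdot X_k|>\varepsilon$ or $|w_k\cdot X_k-t|\le\varepsilon$. By Chebyshev's inequality and (L1), this has probability at most $4\varepsilon^2+2\varepsilon$.

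Suppose $\rho_k\ge\varepsilon^2$. By (L1), passing to the coupled variables of Theorem 1(c) costs at most $5\varepsilon$. Condition on the common shift and put $s=t-m_k\cdot X'_k$. The two events become
$$u_k\cdot Z>s/\rho_k\qquad\text{and}\qquad u_k'\cdot Z>s/\rho_k'.$$
Replacing $\rho_k'$ by $\rho_k$ costs at most $|\log(\rho_k/\rho_k')|\le\varepsilon$. The variables $Z_\pm=(u_k\pm u_k')\cdot Z/2$ are independent, and the events now disagree with probability
$$\Pr(|Z_+-s/\rho_k|<|Z_-|)\le\Pr(|Z_+|<|Z_-|)=\tfrac1\pi\arccos(u_k\cdot u_k').$$
The inequality holds because a centred Gaussian law gives most mass to a centred interval. This proves (10).

*Step 3: merging the components.* Put $U=(\sqrt{\pi_k}\,u_k)_{k\le K}\in S^{Kd-1}$. By (10), (6) and Jensen's inequality,
$$\tfrac12P(H\triangle H')\le\xi(1)-\sum_k\pi_k\hat\xi(u_k\cdot u_k')+C\varepsilon\le\xi(1)-\hat\xi(U\cdot U')+C\varepsilon.$$

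We show that the vectors $U$ of a cell lie close to a subspace of dimension at most $d+1$. Let $\bar r_k,\bar\rho_k$ be the parameters of one fixed member of the cell. Put
$$\tilde u_k=(A_kv/\bar r_k-m_k)/\bar\rho_k$$
if $\bar\rho_k\ge\varepsilon^2$, and $\tilde u_k=e_1$ otherwise. The definition of the cells gives $|\tilde u_k-u_k|\le4\varepsilon$.

The vector $\tilde U=(\sqrt{\pi_k}\,\tilde u_k)_k$ is an affine function of $v$. It therefore lies in a fixed subspace of dimension at most $d+1$. The unit vector $u_H=\tilde U/|\tilde U|$ is within $8\varepsilon$ of $U$. Since $\hat\xi$ is $\frac12$-Hölder,
$$\tfrac12E(W_H-W_{H'})^2\le\xi(1)-\hat\xi(u_H\cdot u_{H'})+C\sqrt\varepsilon .$$
By Proposition 2, the expected maximum of $W$ over the cell is at most
$$\kappa\sqrt{d+1}+C\big(\sqrt\varepsilon\log|T_\eta|\big)^{1/2}.$$

*Step 4: all cells.* By Gaussian concentration, each of these maxima is sub-Gaussian about its mean, with variance proxy 1. There are $e^{o(d)}$ cells, so maximizing over them adds only $o(\sqrt d)$. Proposition 1(ii) now gives
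$$\sqrt{n/d}\;E\Delta_n\le\kappa+C\big(\sqrt\varepsilon\log(1/\eta)\big)^{1/2}+C\sqrt{\eta\log(1/\eta)}+o(1).$$
Let $\varepsilon\to0$ and then $\eta\to0$. □

*Proof of (ii):* A linear change of coordinates makes every $A_k$ the identity. Let $V$ be the subspace orthogonal to all $\mu_k-\mu_1$. Its dimension is $\ell=(1-o(1))d$. For unit vectors $u\in V$ put $H_u=\{x:u\cdot(x-\mu_1)>0\}$. In component $k$ this is the event $u\cdot X_k>0$.

Fix $p$, $\eta$ and $\varepsilon$. Apply Theorem 1 to the projections of the $X_k$ onto $V$, which are isotropic and log-concave. Call $u$ *good* if the components with $m_k(u)\ne0$ have total weight at most $\varepsilon$. By Theorem 1(b) and Markov's inequality, the good set has measure $1-o(1)$. For good $u,u'$, Theorem 1(c) and (L1) give

$$P(H_u\triangle H_{u'})\ge\tfrac1\pi\arccos(u\cdot u')-C\varepsilon\ge E\big(\Gamma_p(u)-\Gamma_p(u')\big)^2-C\varepsilon. \tag{11}$$

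Let $N$ be a Euclidean $\eta$-net of the unit sphere of $V$ with $|N|\le(3/\eta)^\ell$. The mean squared increments of $\Gamma_p$ are at most $\xi_p'(1)|u-u'|^2$. Dudley's entropy bound therefore gives
$$E\max_N\Gamma_p\ge\big(\kappa_p-C_p\eta\sqrt{\log(3/\eta)}-o(1)\big)\sqrt\ell.$$

Let $O$ be a uniformly random rotation of $V$, independent of $\Gamma_p$. Given $\Gamma_p$, it sends the maximizer over $N$ to a good point with probability $1-o(1)$. Apply this to the positive part of the maximum, and note that the negative part of a maximum over a nonempty set has mean at most 1. We find a deterministic $O$ for which $N'=\{u\in N:Ou\text{ is good}\}$ satisfies
$$E\max_{N'}\Gamma_p\ge(1-o(1))E\max_N\Gamma_p-1.$$

Put $T=\{H_{Ou}:u\in N'\}$. Rotations preserve inner products, so (11) and (2) yield
$$E\max_TW\ge\Big(\kappa_p-C_p\eta\sqrt{\log(3/\eta)}-C\sqrt{\varepsilon\log(3/\eta)}-o(1)\Big)\sqrt d.$$
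Apply Proposition 1(i). Then let $\varepsilon\to0$, $\eta\to0$ and $p\to\infty$, in this order. Proposition 3 completes the proof. □

Only the published bound (L2) has been used. Recent preprints prove that $\psi$ is bounded (Bizeul et al., 2026; Song and Zhang, 2026). With that input, the map in Theorem 1 takes at most $d^{C_\varepsilon}$ values, and Theorem 2 holds for $K=o(d/\log d)$.

## 6 Depth and the choice of $L$ and $S$

Let $D(x|P)$ be the halfspace depth of $x$, that is, the infimum of $P(H)$ over closed halfspaces containing $x$. We first answer the questions of Section 1.1.

**Corollary 1 (The benchmark problems).** *Let $P$ be a log-concave density, and let $d\to\infty$ and $n/d\to\infty$. The following hold in probability.*

*(i) For independent fair labels, $\min_H\hat{\mathcal E}_n(H)=\frac12-(\kappa+o(1))\sqrt{d/n}$.*

*(ii) $\sup_x|D(x|P_n)-D(x|P)|\le(\kappa+o(1))\sqrt{d/n}$.*

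*(iii) If $P$ is symmetric about $\mu$, then $D(\mu|P_n)=\frac12-(\kappa+o(1))\sqrt{d/n}$. So equality holds in (ii).*

*Proof:* In (i), every rule has risk $1/2$, so the minimum equals $1/2-\Delta_n$. For (ii), take $Y\equiv0$ and note that the left side is at most $\Delta_n$. Part (iii) follows from the last sentence of Theorem 2(ii). □

Now consider curves observed at common fixed points. Their location-slope transform is linear. Suppose each of the two classes is a Gaussian process, a scale mixture of one, or a log-concave process. Then the transformed data satisfy (M) with $K=2$, provided the two scatter matrices are nonsingular and comparable as required there.

Let $\mathcal J$ be a set of pairs $(L,S)$ for which the assumptions of Theorem 2 hold. Suppose that the smallest dimension $L+S$ in $\mathcal J$ tends to infinity and the largest is $o(n)$. Choose $(\hat L,\hat S,\hat H)$ by minimizing
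$$\hat{\mathcal E}_n(H)+\lambda\sqrt{(L+S)/n}.$$

**Corollary 2 (Minimal penalty).**

*(i) If $\lambda>\kappa$, then with probability tending to one,*
$$\mathcal E(\hat H)\le\min_{(L,S)\in\mathcal J}\Big\{\inf_H\mathcal E(H)+(\lambda+o(1))\sqrt{(L+S)/n}\Big\}.$$

*(ii) If $\lambda<\kappa$, the features are log-concave and the labels are independent fair coin tosses, then $(\hat L+\hat S)/\max_{\mathcal J}(L+S)\to1$ in probability.*

*Proof:* At most $d+1$ pairs have dimension $d$, and $\sum_d(d+1)e^{-2t^2d}$ converges for every $t>0$. By (9), the conclusions of Theorem 2 thus hold simultaneously over $\mathcal J$ with probability tending to one.

In case (i), $\mathcal E(\hat H)$ is then at most the minimal value of the criterion. Bound this value by the criterion at a fixed nearly optimal rule for each pair, and apply Hoeffding's inequality to these rules.

In case (ii), the criterion minimized over $H$ equals $\frac12-(\kappa-\lambda+o(1))\sqrt{(L+S)/n}$, uniformly over $\mathcal J$. The claim follows. □

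Under (M), the logarithmic factor in the penalty of Mosler and Mozharovskyi (2014) can thus be replaced by any constant above $\kappa$, and by no smaller one. Theorem 2(i) holds for all linear rules at once. In particular it covers linear discriminant analysis, which these authors use for screening.

## 7 Conclusions

On the line, the Kolmogorov distance has the same law for all continuous populations. We have shown that its halfspace version regains such a property in high dimension: to first order, it is the same for all log-concave populations. The constant $\kappa$ gives the overfitting of linear rules, the uniform error of halfspace depth for symmetric populations, and the minimal penalty for selecting a dimension. It is also the sharp upper constant over the mixtures (M).

Three questions remain open. For mixtures with different matrices $A_k$ we have proved only the upper bound. The compactness step in Theorem 1 gives no rate for the $o(1)$ terms. Finally, we do not know whether $\kappa$ is an upper bound for every distribution. The lower bound does need some assumption: the uniform distribution on the vertices of a simplex has constant $(2\pi)^{-1/2}$.

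## A Proof of Proposition 1

*(i)* Put $S_H=\sqrt n(\mathcal E(H)-\hat{\mathcal E}_n(H))$ for $H\in T$. Then $S=n^{-1/2}\sum_i\omega_i$, with i.i.d. centred vectors satisfying $\|\omega_i\|_\infty\le1$. Let $G$ be an independent centred Gaussian vector with the same covariance $\Sigma$. The vector $W$ is distributed as $(G_H+g\,\mathcal E(H))_H$ with an independent standard normal $g$. So the expected maxima of $G$ and $W$ differ by at most 1.

Let $\Phi(x)=\beta^{-1}\log\sum_He^{\beta x_H}$. It differs from the maximum by at most $\beta^{-1}\log|T|$. The absolute values of its third partial derivatives sum to at most $6\beta^2$. For $V=\sqrt s\,S+\sqrt{1-s}\,G$, Gaussian integration by parts gives
$$\frac d{ds}E\Phi(V)=\frac12\Big(\frac1{\sqrt{sn}}\sum_iE[\omega_i\cdot\nabla\Phi(V)]-E\langle\nabla^2\Phi(V),\Sigma\rangle\Big).$$
Expand $\nabla\Phi(V)$ about $V_i=V-\sqrt{s/n}\,\omega_i$, which is independent of $\omega_i$. This gives
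$$E[\omega_i\cdot\nabla\Phi(V)]=\sqrt{s/n}\;E\langle\nabla^2\Phi(V_i),\Sigma\rangle+O(\beta^2s/n).$$
The entries of $\Sigma$ are bounded by 1, so replacing $V_i$ by $V$ adds an error of the same order. The derivative is thus $O(\beta^2/\sqrt n)$. Optimizing over $\beta$ yields
$$|E\max S-E\max G|\le C(\log|T|)^{2/3}n^{-1/6}=O\big(\sqrt d\,(d/n)^{1/6}\big).$$

*(ii)* By Haussler (1995), under any probability measure the halfspaces have an $L^1$-net of radius $\eta$ and size at most $(C/\eta)^{Cd}$. Let $T_\eta$ be such a net for $P$.

Since $|f_H-f_{H'}|=1_{H\triangle H'}$, the differences $f_H-f_{H'}$ have uniform $L^2$ covering numbers at most $(C/s)^{Cd}$ at radius $s$. Those with $P(H\triangle H')\le\eta$ have second moment at most $\eta$. For a class bounded by 1 with these two properties, Corollary 5.1 of Chernozhukov et al. (2014) bounds the expected supremum of the normalized empirical process by
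$$C\sqrt{\eta d\log(1/\eta)}+Cd\log(1/\eta)/\sqrt n.$$
The second term is $o(\sqrt d)$. Combining this with (i) proves (ii). □
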